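\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Soliton resolution for the FPU lattices]
{Soliton resolution outside the sound cone and stability of $N$-solitons
of the FPU lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
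\begin{abstract}
We prove that every solution of the FPU lattice equation with small energy
resolves, outside the sound cone, into a sum of solitary waves that separate
from each other. The initial data need not be localized, slowly varying
or close to solitary waves. We also prove that $N$-solitons of amplitude
$\eps^2$ are orbitally and asymptotically stable under $l^2$-perturbations
of the optimal order $\eps^{3/2}$, and that they survive collisions.

The main tool is a functional that is exactly monotone along the flow,
although the lattice is not integrable. It is the threshold for the
solvability of a discrete Riccati equation built from the travelling waves.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}
We are concerned with the long time behavior of the Fermi-Pasta-Ulam (FPU)
chain
$$\ddot q(t,n)=V'(q(t,n+1)-q(t,n))-V'(q(t,n)-q(t,n-1)),
\qquad (t,n)\in\R\times\Z.$$
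In terms of $r(n)=q(n+1)-q(n)$, $p=\dot q$ and $u={}^t(r,p)$, the equation is
\begin{equation}\label{eq:FPU}
\dot r(n)=p(n+1)-p(n),\qquad \dot p(n)=V'(r(n))-V'(r(n-1)),
\end{equation}
and it conserves $H(u)=\sum_n(\frac12p(n)^2+V(r(n)))$. We assume
\begin{equation}\tag{H1}
V\in C^\infty(\R;\R),\quad V(0)=V'(0)=0,\quad V''(0)=1,\quad V'''(0)\ne0,
\end{equation}
and we rescale $u$ so that $V'''(0)=1$. Solutions with small data in $l^2$
are global and remain small.

Linear waves travel with speed at most $1$. Supersonic solitary waves
$u_c(n-ct)$ were found by Friesecke and Wattis \cite{FW}. Friesecke and Pego
\cite{FP1} showed that for $c=1+\eps^2/6$ and small $\eps$ there is a unique
single hump wave, up to translation, and that
$r_c(x)\approx\eps^2\sech^2\eps x$. Thus $\|u_c\|_{l^2}$ is of order
$\eps^{3/2}$. Waves with $c<-1$ are obtained by reflection.

Since Zabusky and Kruskal \cite{ZK}, solutions have been expected to break up
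into solitary waves and slower radiation. For the integrable Toda lattice and
localized data this is known by inverse scattering
(Kr\"uger and Teschl \cite{KT}, Lin, Yan and Zhang \cite{LYZ}).
For general $V$, the KdV approximation describes long waves on the time scale
$\eps^{-3}$ (Schneider and Wayne \cite{SW}; see Koch and Liu \cite{KL} for
$L^2$ data).

The results for $t\to\infty$ that we know of concern
neighborhoods of solitary waves. One small wave is asymptotically stable in a
weighted space (Friesecke and Pego \cite{FP2}) and in $l^2$ (Mizumachi
\cite{Mi1}). Hoffman and Wayne \cite{HW} treated two counter-propagating waves.
The closest work to ours is Mizumachi \cite{Mi2}; see also \cite{Mi3}.
Theorem 1.1 of \cite{Mi2} gives orbital and asymptotic stability of $N$
co-propagating waves, ordered by speed, if the perturbation is smaller than
$\delta\eps^2$ in $l^2$ and the distances are at least of order
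$\eps^{-1}|\log\eps|$.

Our main result removes the assumption that the data are close to solitary
waves.

\begin{theorem}\label{thm:1}
Assume {\rm(H1)}. There exists $\delta_0>0$ with the following property.
Let $u(t)$ be a solution of \eqref{eq:FPU} with $\|u(0)\|_{l^2}\le\delta_0$.
Then there are an at most countable, possibly empty, family of speeds $c_i$
with $|c_i|>1$ and $C^1$-functions $x_i(t)$ such that
$\sum_iH(u_{c_i})\le H(u(0))$,
$$\lim_{t\to\infty}\dot x_i(t)=c_i,\qquad
\lim_{t\to\infty}|x_i(t)-x_j(t)|=\infty\quad(i\ne j),$$
and for every $s>1$,
\begin{equation}\label{eq:resolution}
\lim_{t\to\infty}\Bigl\|u(t)-\sum_{|c_i|\ge s}u_{c_i}(\cdot-x_i(t))
\Bigr\|_{l^2(|n|\ge st)}=0 .
\end{equation}
\end{theorem}

The sum in \eqref{eq:resolution} is finite, and $\delta_0$ does not depend on
$s$. Near an $N$-soliton we can say which waves appear.

\begin{theorem}\label{thm:2}
Let $a_1<\dots<a_N$ be nonzero real numbers,
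$c_{i,0}=\sgn(a_i)(1+a_i^2\eps^2/6)$ and $c_*=1+\eps^2\min_ia_i^2/24$.
There exist positive numbers $\eps_0$, $\delta_1$, $L_0$, $\gamma_0$ and $A_0$
with the following property. Suppose $0<\eps<\eps_0$, $L\ge L_0$ and that
$u(t)$ solves \eqref{eq:FPU} with
$$u(0)=\sum_{i=1}^Nu_{c_{i,0}}(\cdot-x_{i,0})+v_0,\qquad
\|v_0\|_{l^2}\le\delta_1\eps^{\frac32},\qquad \eps(x_{i+1,0}-x_{i,0})\ge L.$$
Put $\eta=\|v_0\|_{l^2}+\eps^{\frac32}e^{-\gamma_0L}$. Then there are
$C^1$-functions $x_i(t)$ and speeds $c_{i,+}$ such that
\begin{gather}
\label{eq:orbital}
\sup_{t\ge0}\Bigl\|u(t)-\sum_{i=1}^Nu_{c_{i,0}}(\cdot-x_i(t))\Bigr\|_{l^2}
\le A_0\eta,\\
\label{eq:asymp}
\lim_{t\to\infty}\Bigl\|u(t)-\sum_{i=1}^Nu_{c_{i,+}}(\cdot-x_i(t))
\Bigr\|_{l^2(|n|\ge c_*t)}=0,\\
\label{eq:speeds}
\lim_{t\to\infty}\dot x_i(t)=c_{i,+},\qquad
|c_{i,+}-c_{i,0}|\le A_0\eps^{\frac12}\eta .
\end{gather}
\end{theorem}

Since $L_0$ does not depend on $\eps$, the KdV approximation can carry the
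solution through collisions until Theorem \ref{thm:2} applies.

\begin{corollary}\label{cor:3}
Let $\varphi(T,Y)$ be any $N$-soliton solution of
$\varphi_T+\varphi_{YYY}+12\varphi\varphi_Y=0$ with amplitudes $a_i^2$,
$0<a_1<\dots<a_N$, and let $\alpha>0$. There exist $\delta$, $\eps_0>0$ such
that if $0<\eps<\eps_0$ and
$\|u(0)-\eps^2\varphi(0,\eps\,\cdot)\,{}^t(1,-1)\|_{l^2}\le\delta\eps^{3/2}$,
then \eqref{eq:asymp} holds for some $x_i(t)$ and $c_{i,+}$ with
$\dot x_i\to c_{i,+}$ and $|c_{i,+}-c_{i,0}|\le\alpha\eps^2$.
\end{corollary}

\begin{remark}
The exponent $3/2$ in Theorem \ref{thm:2} is optimal, because
$v_0=-u_{c_{1,0}}(\cdot-x_{1,0})$ removes one wave. The example $N=1$,
$v_0=u_{c'}-u_{c_{1,0}}$ shows that the term $\eps^{1/2}\|v_0\|_{l^2}$ in
\eqref{eq:speeds} is necessary. A bound quadratic in $v_0$, as stated in
\cite{Mi2}, requires that the initial speeds be modulated first.
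\end{remark}

\begin{remark}
We prove nothing about large data or about the interior of the cone. The
remainder need not disperse there: if $V^{(4)}(0)>2V'''(0)^2$, there are
breathers of small amplitude (James \cite{Ja}).
\end{remark}

The proofs in \cite{FP2,Mi1,Mi2} rest on exponential decay for the linearized
equation, and so they need a reference wave. We use a monotonicity formula
instead. Its model is an identity for the KdV equation of Corollary
\ref{cor:3}. Let $\phi>0$ be the normalized ground state of
$\pd_Y^2+2\varphi$, with eigenvalue $\lambda>0$. Let $w=\phi_Y/\phi$, and let
$\tilde\varphi=\varphi+w_Y$ be the Darboux transform. A formal computation gives
$$\frac{d}{dT}\int\phi^2(Y)\int_Y^\infty\tilde\varphi^2
=-\int\phi^2\bigl(3\tilde\varphi_Y^2+8w\tilde\varphi\tilde\varphi_Y
+6w^2\tilde\varphi^2+2\lambda\tilde\varphi^2\bigr),$$
and the integrand is positive definite. FPU has no Lax operator, but its
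travelling waves still define a Riccati equation. We shift the spectral
parameter in this equation by a multiple of the energy lying to the right. The
resulting ``eigenvalue'' $\Lambda$ increases in time, because a lattice version
of the dissipation above dominates the defect of integrability.

Several ingredients come from earlier work. Riccati variables were applied to
the stability of KdV solitons by Merle and Vega \cite{MV} and Buckmaster and
Koch \cite{BK}, and B\"acklund transformations to the Toda lattice by Mizumachi
and Pego \cite{MP}. Comparing the motion of two conserved densities is an idea
of Tao \cite{Ta}. Combining monotonicity with limit solutions is due to Martel
and Merle \cite{MM}. The scheme of the proof of Theorem \ref{thm:2} is that of
Martel, Merle and Tsai \cite{MMT}, with $\Lambda$ replacing the missing second
conservation law. The center manifold reduction of travelling waves is due to
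Iooss \cite{Io}.

The paper is organized as follows. Section \ref{sec:waves} describes small
travelling waves. In Section \ref{sec:mono} we define $\Lambda$ and prove its
monotonicity. Section \ref{sec:virial} shows that no energy travels
supersonically where $\Lambda$ tends to $0$. Theorem \ref{thm:1} is proved in
Section \ref{sec:thm1}, and Theorem \ref{thm:2} and Corollary \ref{cor:3} in
Section \ref{sec:thm2}.

We close with some notation. We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for
the norm and the inner product of $l^2$. The relation $a\lesssim b$ means
$a\le Cb$, and $a\asymp b$ means $a\lesssim b\lesssim a$. The letter $\gamma$
stands for small positive constants. ``Smooth'' means $C^m$ near the origin for
a large fixed $m$. We give the variables $w,q,b$ weight $1$ and the variables
$\mu,\nu,\zeta$ weight $2$. The symbol $O_j$ denotes a term bounded by a
constant times the $j$-th power of the weighted size of the variables at hand,
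such as $|w|+|\mu|^{1/2}+|\zeta|^{1/2}$. For a smooth function this is a
condition on its Taylor polynomial, so it can be differentiated.

\section{Travelling waves near the origin}
\label{sec:waves}
Put $z_{2n}=-p(n)$, $z_{2n+1}=r(n)$, $h_0(z)=z^2/2$ and $h_1=V$. The index
$\sigma\in\{0,1\}$ denotes a parity, and an index $k\in\Z$ on a function such
as $h_\sigma$ is read modulo $2$. Note that $h_\sigma'''(0)=\sigma$.
With $f_k=h_k'(z_k)$ and $\cE_k(z)=\sum_{i\ge k}h_i(z_i)$,
equation \eqref{eq:FPU} gives
\begin{equation}\label{eq:z}
\dot z_k=X(z)_k:=f_{k-1}-f_{k+1},\qquad \frac{d}{dt}\cE_k(z)=f_{k-1}f_k .
\end{equation}
All speeds are doubled in the variable $k$. The symmetry
$z_k\mapsto(-1)^{k+1}z_{-k}$ reverses the direction of motion.

Let $\cA F(x)=\frac12\int_{x-1}^{x+1}F$. Profiles $Z_\sigma(x)$ with
$F_\sigma=h_\sigma'(Z_\sigma)$ and $cZ_\sigma=\cA F_{1-\sigma}$ give a
solution $z_k=Z_k(k-2ct)$. These conditions amount to
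\begin{equation}\label{eq:tw}
F_0=c^{-1}\cA F_1,\qquad c^2(V')^{-1}(F_1)=\cA^2F_1 .
\end{equation}
Differentiation shows that \eqref{eq:tw} has the first integral
$$\Gamma=2c\{h_0(Z_0(x))+h_1(Z_1(x))\}
-\int_x^{x+1}\{F_0(y)F_1(y-1)+F_1(y)F_0(y-1)\}\,dy .$$
We need the local solutions on the level $\Gamma=0$, including those that do
not extend to solitary waves.

\begin{lemma}\label{lem:cm}
There are smooth functions $c(\mu)=1+\mu/6+O(\mu^2)$ and $B(R,\mu)$, with
$B(0,0)=1$, such that the following holds. Let $R=\mu-w^2$, and let $\Phi^x$ be
the local flow of $D=-\frac12RB(R,\mu)\pd_w$ in the $(w,\mu)$-plane. For
$(w,\mu)$ near $0$, the function $F_1(x)=R\circ\Phi^x(w,\mu)$ solves
\eqref{eq:tw} for $|x|\le3$, with $c=c(\mu)$ and $\Gamma=0$. Every small
solitary wave with $c$ near $1$ arises in this way from some $\mu>0$.
\end{lemma}

See Appendix \ref{sec:app} for the proof. We now regard $F_1=R$ and
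$F_0=c^{-1}\cA F_1$ as functions of $(w,\mu)$, where
$\cA F=\frac12\int_{-1}^1F\circ\Phi^x\,dx$. The reflection $w\mapsto-w$
reverses the flow, and $DR=wBR$. Hence $F_\sigma/R$ is smooth, even in $w$ and
equal to $1+O_2$. Let $Q_\sigma=w+O_3$ be the smooth odd solution of
$-2cDQ_\sigma=F_\sigma$. We use $q=Q_\sigma$ as a coordinate in place of $w$,
and define
\begin{gather*}
P_\sigma(Q_\sigma,\mu)=Q_{1-\sigma}\circ\Phi^{-1},\qquad
Z_\sigma(q,\mu)=P_\sigma(q,\mu)+P_\sigma(-q,\mu),\\
e_\sigma(q,\mu)=\tfrac12h_\sigma(Z_\sigma(0,\mu))+\int_0^qF_\sigma P_\sigma'\,dq .
\end{gather*}
Here and below $F_\sigma$ is written as a function of $(q,\mu)$, a prime on
$P_\sigma$ means $\pd_q$, and $\mu$ is often suppressed.

\begin{lemma}\label{lem:P}
Near the origin,
\begin{gather}
\label{eq:P1}
P_{1-\sigma}(-P_\sigma(q))=-q,\qquad
F_{1-\sigma}(P_\sigma(q))=P_\sigma'(q)F_\sigma(q),\qquad
F_\sigma=h_\sigma'(Z_\sigma),\\
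\label{eq:P2}
e_\sigma(q)+e_\sigma(-q)=h_\sigma(Z_\sigma(q)),\qquad
e_\sigma(q)+e_{1-\sigma}(-P_\sigma(q))=0,\\
\label{eq:P3}
P_\sigma=q+\frac{\mu-q^2}{2}-\frac\sigma2\mu q+\frac{1+\sigma}{6}q^3+O_4,
\qquad e_\sigma=\mu q-\frac{q^3}{3}+O_4 .
\end{gather}
\end{lemma}
\begin{proof}
By reflection, $Q_{1-\sigma}\circ\Phi^1=-P_\sigma(-Q_\sigma)$. This gives the
first identity in \eqref{eq:P1}. It also gives
$Z_\sigma=c^{-1}\cA F_{1-\sigma}$, whence the third by \eqref{eq:tw}. The second
follows by applying $D$ to the definition of $P_\sigma$.

Both identities in \eqref{eq:P2} hold after differentiation in $q$, by
\eqref{eq:P1}. The first holds at $q=0$. For the second take
$q=Q_\sigma(\Phi^{1/2}(0,\mu))$, so that
$-P_\sigma(q)=Q_{1-\sigma}(\Phi^{1/2}(0,\mu))$. In terms of the even profiles
along the orbit of $(0,\mu)$, its left side is
$$\tfrac12\{h_0(Z_0(0))+h_1(Z_1(0))\}
-\frac1{2c}\int_0^{1/2}\{F_0(y)F_1(y-1)+F_1(y)F_0(y-1)\}\,dy
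=\frac{\Gamma}{4c}=0 .$$

The functions $Q_0$ and $c^{-1}\cA Q_1$ are odd and have the same derivative,
so they coincide. Since $Dw=-\frac12R+O_4$ and $D^2w=-\frac12wR+O_5$, we get
$$Q_0=Q_1-\tfrac16\mu w-\tfrac1{12}wR+O_4,\qquad
Q_\sigma\circ\Phi^{-1}=Q_\sigma+\tfrac12R-\tfrac14wR+O_4 .$$
These imply \eqref{eq:P3}.
\end{proof}

Let $\mu>0$. The solitary wave with speed $c(\mu)$ and center $x$ is
\begin{equation}\label{eq:sol}
Z^{\mu,x}_k=Z_k(b_k,\mu)=b_{k-1}-b_{k+1},\qquad b_k=Q_k(\Phi^{k-x}(0,\mu)).
\end{equation}
The zeros of $F_\sigma$ are $\pm q_\sigma(\mu)$, where
$q_\sigma=Q_\sigma(\sqrt\mu,\mu)$. Let $H_\mu$ be the energy of the wave.
By \eqref{eq:P2}, $e_k(b_k)-e_{k+1}(b_{k+1})=h_k(Z^{\mu,x}_k)$, and therefore
\begin{equation}\label{eq:Hmu}
e_\sigma(\pm q_\sigma)=\pm\tfrac12H_\mu,\qquad
\cE_k(Z^{\mu,x})=e_k(b_k)+\tfrac12H_\mu .
\end{equation}
So $H_\mu$ is a smooth function of $\sqrt\mu$ with leading term
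$\frac43\mu^{3/2}$. It is increasing and convex in $\mu$.

Put $\kappa=\sqrt\mu B(0,\mu)$. As $w\to\pm\sqrt\mu$ we have
$R\circ\Phi^x/R\to e^{\pm\kappa x}$. Dividing \eqref{eq:tw} by $R$, we find
$c=\sinh\kappa/\kappa$ and $F_0/F_1\to1$. Hence \eqref{eq:P1} gives
\begin{equation}\label{eq:tail}
P_\sigma'(\pm q_\sigma)=e^{\mp\kappa},\qquad c(\mu)=\sinh\kappa/\kappa .
\end{equation}
Finally, rescale the equation for $w$ by $\sqrt\mu$. We see that for each
parity $\mu^{-1}Z^{\mu,x}_k$ is a function of $\sqrt\mu(k-x)$ that tends to
$\sech^2(\cdot/2)$, with its derivatives, as $\mu\to0$. For $\mu\asymp\eps^2$
and $j,l\le2$,
\begin{equation}\label{eq:size}
|\pd_x^j\pd_\mu^lZ^{\mu,x}_k|\lesssim\eps^{2+j-2l}e^{-\gamma\eps|k-x|}.
\end{equation}

\section{A monotonicity formula}
\label{sec:mono}
Let $0<\theta\le1$. The constants in this section do not depend on $\theta$.
Let $\mu=M_\sigma(b,\nu)$ be the solution of $\mu+\theta e_\sigma(b,\mu)=\nu$,
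and put
$$G_\sigma(b,\nu)=P_\sigma(b,M_\sigma(b,\nu))=b+\tfrac12(\nu-b^2)+O_3 .$$
Fix $\beta>0$ so small that for $|b|,|\nu|\le\beta$,
$$\tfrac12\le\pd_bG_\sigma\le2,\quad \tfrac14\le\pd_\nu G_\sigma\le1,\quad
\pd_b^2G_\sigma\le-\tfrac12,\quad G_\sigma\le b-\tfrac13b^2+|\nu| .$$
From now on $\|z\|\le\delta$, where $\delta$ is small compared with $\beta^2$.
We call a sequence $b\colon\Z\to[-\beta,\beta]$ \emph{admissible for $z$ at
level} $\lambda\in[0,\beta/2]$ if
\begin{equation}\label{eq:riccati}
b_{k+1}\le G_k(b_k,\nu_k)-z_k,\qquad \nu_k=\lambda+\theta\cE_k(z),
\qquad k\in\Z .
\end{equation}
Let $\Lambda(z)=\Lambda_\theta(z)$ be the least level at which an admissible
sequence exists. The zero sequence is admissible at level
$4\|z\|_{l^\infty}$, and the least level is attained by compactness. Raising
the level preserves admissibility and can absorb a change of $z$, so
\begin{equation}\label{eq:lip}
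0\le\Lambda(z)\le4\|z\|_{l^\infty},\qquad
|\Lambda(z)-\Lambda(z')|\lesssim\|z-z'\| .
\end{equation}

Admissible sequences satisfy $b_k^2\le\beta_1^2:=12\sup_i(\nu_i+|z_i|)$.
Indeed, $G_k(b,\nu_k)-z_k\le b-b^2/4$ for $|b|\ge\beta_1$. Hence a sequence with
$b_k<-\beta_1$ would leave $[-\beta,\beta]$ to the right of $k$, and one with
$b_k>\beta_1$ would leave it to the left. In particular $|b_k|\lesssim\sqrt\delta$
at levels $\lambda\lesssim\delta$.

The supremum of all sequences admissible at
level $\Lambda(z)$ is admissible. It satisfies \eqref{eq:riccati} with equality,
since otherwise some $b_{k+1}$ could be raised. We call it the \emph{Riccati
solution} of $z$.

\begin{lemma}\label{lem:gradient}
Suppose $\Lambda(z)>0$, and let $b$ be the Riccati solution of $z$.
\begin{enumerate}
\item We have $b_k\pm q_k(\mu_\pm)\to0$ as $k\to\pm\infty$, where
\begin{equation}\label{eq:mupm}
\mu_+-\tfrac\theta2H_{\mu_+}=\Lambda(z),\qquad
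\mu_-+\tfrac\theta2H_{\mu_-}=\Lambda(z)+\theta H(z).
\end{equation}
\item There is an exponentially decaying positive sequence $\rho$ such that
$\rho_{k-1}=\rho_k\pd_bG_k(b_k,\nu_k)$ and such that the numbers
$\pi_k:=\rho_k\pd_\nu G_k(b_k,\nu_k)$ have sum $1$. With
$g_k=\rho_k-\theta f_k\sum_{i\le k}\pi_i$,
\begin{equation}\label{eq:subgrad}
\Lambda(z+v)\ge\Lambda(z)+\la g,v\ra-C\|v\|^2 .
\end{equation}
\end{enumerate}
Moreover, $\Lambda(Z^{\mu,x})=\mu-\frac\theta2H_\mu$.
\end{lemma}
\begin{proof}
Let $\nu_\pm=\lim_{k\to\pm\infty}\nu_k>0$. For large $\pm k$, the increasing map
$b_k\mapsto b_{k+1}$ moves each point with $|b_k|\le\frac12\sqrt{\nu_\pm}$ up by
at least $\nu_\pm/8$. So at each end of $\Z$ one of two cases occurs.
Either $b_k\ge\frac12\sqrt{\nu_\pm}$ eventually, and then
$\pd_bG_k\le1-\gamma\sqrt{\nu_\pm}$; or $b_k\le-\frac12\sqrt{\nu_\pm}$
eventually, and then $\pd_bG_k\ge1+\gamma\sqrt{\nu_\pm}$.

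Suppose we are not in the first case at $-\infty$ and the second at $+\infty$.
Then $y_{k+1}=(\pd_bG_k)y_k-1$ has a bounded solution. It is obtained by solving
forward from $-\infty$, backward from $+\infty$, or outward from $0$, according
to the case. For small $s>0$, the sequence $b+sy$ satisfies \eqref{eq:riccati}
with margin $s/2$. This contradicts the minimality of the level.

Hence $\rho$ decays exponentially. By \eqref{eq:Hmu}, the sequences
$\mp q_k(\mu_\pm)$ solve the limiting recursions at $\pm\infty$. Their
differences from $b$ are bounded solutions of hyperbolic linear recursions with
forcing that tends to $0$. This proves (1).

Let $b'$ be admissible for $z+v$ at level $\lambda'$, with corresponding
$\nu_k'$. Since $G_k$ is uniformly concave in $b$,
$$b_{k+1}'-b_{k+1}\le(\pd_bG_k)(b_k'-b_k)
+(\pd_\nu G_k)\{\nu_k'-\nu_k+C(\nu_k'-\nu_k)^2\}-v_k .$$
Multiplying by $\rho_k$ and summing, we have
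\begin{equation}\label{eq:test}
\la\rho,v\ra\le\sum_k\pi_k\{\nu_k'-\nu_k+C(\nu_k'-\nu_k)^2\}.
\end{equation}
Take $\lambda'=\Lambda(z+v)$. Then
$\nu_k'-\nu_k=\lambda'-\Lambda(z)+\theta\sum_{i\ge k}f_iv_i+O(\|v\|^2)$, which is
$O(\|v\|)$ by \eqref{eq:lip}. This gives \eqref{eq:subgrad}.

Finally, by \eqref{eq:Hmu} the sequence $b$ in \eqref{eq:sol} satisfies
\eqref{eq:riccati} with equality at level $\mu-\frac\theta2H_\mu$, and it has
the limits in (1). The corresponding inequality \eqref{eq:test}, with $v=0$,
excludes slightly lower levels.
\end{proof}

For the Riccati solution we introduce
$$\mu_k=M_k(b_k,\nu_k),\qquad x_k=b_k,\qquad y_k=-P_{k+1}(b_{k+1},\mu_{k+1}),
\qquad\zeta_k=x_k+y_k .$$
By \eqref{eq:P1} and \eqref{eq:P2}, we have $b_{k+1}=-P_k(y_k,\mu_{k+1})$ and
\begin{equation}\label{eq:cell}
z_k=P_k(x_k,\mu_k)+P_k(y_k,\mu_{k+1}),\qquad
\mu_k-\mu_{k+1}=\theta S_k(x_k,y_k,\mu_k,\mu_{k+1}),
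\end{equation}
where
$$S_\sigma(x,y,\mu,\mu')=h_\sigma\bigl(P_\sigma(x,\mu)+P_\sigma(y,\mu')\bigr)
-e_\sigma(x,\mu)-e_\sigma(y,\mu').$$
The sequence $\zeta$ plays the role of $-\tilde\varphi$ in the introduction.
The next proposition is the heart of the paper.

\begin{proposition}\label{prop:mono}
There are positive numbers $\theta_0$, $\gamma_1$ and $\delta$ such that if
$\|z\|\le\delta$, $\theta\le\theta_0$, $\Lambda(z)>0$ and
\begin{equation}\label{eq:hyp}
\sup_k(|b_k|+\nu_k)\le\gamma_1\theta,
\end{equation}
then $\la g,X(z)\ra\ge0$. Equality holds only if $z=Z^{\mu,x}$ for some $\mu>0$
and $x\in\R$.
\end{proposition}

After decreasing $\delta$, condition \eqref{eq:hyp} holds automatically for
$\theta\in[\theta_0/2,\theta_0]$.

\begin{proof}
\emph{Step 1. An exact identity.}
By \eqref{eq:z},
$$\la g,X(z)\ra=\sum_k(\rho_kf_{k-1}-\rho_{k-1}f_k-\theta\pi_kf_{k-1}f_k).$$
Let $S_{x,k}$ and $S_{y,k}$ be the derivatives of $S_k$ in $x$ and $y$ at the
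point in \eqref{eq:cell}. Fix $k$, and put $p=P_k'(b_k,\mu_k)$ and
$F=F_k(b_k,\mu_k)$. By \eqref{eq:P1} and the evenness of $F_\sigma$,
$$S_{x,k}=p(f_k-F),\qquad S_{y,k-1}=p^{-1}(f_{k-1}-pF).$$
Differentiating $G_k(b,\mu+\theta e_k(b,\mu))=P_k(b,\mu)$ in $b$ gives
$\rho_{k-1}=p\rho_k-\theta\pi_kpF$. Hence the $k$-th summand above equals
$\rho_{k-1}S_{y,k-1}-\rho_kS_{x,k}-\theta\pi_kS_{y,k-1}S_{x,k}$. Completing the
square, we obtain
\begin{equation}\label{eq:exact}
\la g,X(z)\ra=\frac\theta2\sum_k\pi_k(S_{x,k}-S_{y,k-1})^2+\sum_k\rho_kW_k,
\end{equation}
where
$$W_k=S_{y,k}-S_{x,k}-\frac\theta2\Bigl(\frac{\pi_k}{\rho_k}S_{x,k}^2
+\frac{\pi_{k+1}}{\rho_k}S_{y,k}^2\Bigr).$$
Next differentiate in $\mu$ the same identity and its reflected form
$G_{k+1}(-P_k(y,\mu),\mu-\theta e_k(y,\mu))=-y$. This gives
\begin{equation}\label{eq:pi}
\frac{\pi_k}{\rho_k}=\frac{\pd_\mu P_k}{1+\theta\pd_\mu e_k}(x_k,\mu_k),\qquad
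\frac{\pi_{k+1}}{\rho_k}
=\frac{\pd_\mu P_k}{1-\theta\pd_\mu e_k}(y_k,\mu_{k+1}).
\end{equation}

\emph{Step 2. Expansion of $W_k$.}
We drop the indices and write
$$x=w+\tfrac12\zeta,\quad y=-w+\tfrac12\zeta,\quad
\mu_k=\mu+\tfrac12\ell,\quad\mu_{k+1}=\mu-\tfrac12\ell .$$
For the moment $w,\zeta,\mu,\ell$ are independent variables, and a subscript
$\mu$ denotes a derivative.

Let $S^0$ be the value of $S$ at $\ell=0$. It is
even in $w$. By \eqref{eq:P1} and \eqref{eq:P2}, it vanishes to second order
at $\zeta=0$. By \eqref{eq:P3},
$$h''(z)=1+\sigma(\zeta+\mu-w^2)+O_3,\qquad
P'(x)P'(y)=1-\zeta-\sigma(\mu-w^2)+O_3 .$$
Therefore
$$(\pd_\zeta^2-\tfrac14\pd_w^2)S^0=\pd_x\pd_yS^0=h''(z)P'(x)P'(y)
=1+(\sigma-1)\zeta+O_3 .$$
The cancellation of $\mu-w^2$ here is our only use of the KdV limit.
Since $\pd_w^2S^0=O(\zeta^2)$ and $S^0$ is even in $w$, it follows that
\begin{equation}\label{eq:S0}
S^0=\zeta^2\Bigl(\frac12+\frac{\sigma-1}6\zeta+O_4\Bigr),\qquad
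S^0_y-S^0_x=-\pd_wS^0=\zeta^2w\,O_2 .
\end{equation}

At $\ell=0$ we have
$$\pd_\ell z=\tfrac12(P_\mu(x)-P_\mu(y))=-\tfrac\sigma2w+O_2,\qquad
\pd_\ell S=-w+O_2 .$$
So the constraint $\ell=\theta S$ in \eqref{eq:cell} gives
\begin{equation}\label{eq:ell}
\ell=\frac{\theta\zeta^2}{2(1+\theta w)}
\Bigl(1+\frac{\sigma-1}3\zeta+O_3+\theta O_2\Bigr).
\end{equation}
Hence $S_x^2$ and $S_y^2$ both equal
$\zeta^2(1+(\sigma-1)\zeta+O_3+\theta O_2)$.

Let $Z_\mu=\pd_\mu Z(w,\mu)=1+O_2$. At $\ell=0$, both $F_\mu(x)$ and $F_\mu(y)$
equal $Z_\mu+\sigma(\mu-w^2)+O_3$, and both $f-F(x)$ and $f-F(y)$ equal
$\zeta+O_3$. Recall that $S_x=P'(x)(f-F(x))$ and $S_y=P'(y)(f-F(y))$, evaluated
at $\mu_k$ and $\mu_{k+1}$ respectively. We find at $\ell=0$ that
\begin{align*}
\pd_\ell(S_y-S_x)={}&\tfrac12\{P'(x)F_\mu(x)+P'(y)F_\mu(y)\}
+(P'(y)-P'(x))h''(z)\pd_\ell z\\
&-\tfrac12\{P_\mu'(x)(f-F(x))+P_\mu'(y)(f-F(y))\}\\
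={}&\Bigl\{Z_\mu+\sigma(\mu-w^2)-\frac\zeta2-\frac\sigma2\mu
+\frac{1+\sigma}2w^2\Bigr\}-\sigma w^2+\frac\sigma2\zeta+O_3\\
={}&Z_\mu+\frac\sigma2\mu+\frac{1-3\sigma}2w^2+\frac{\sigma-1}2\zeta+O_3 .
\end{align*}
By \eqref{eq:pi} and \eqref{eq:P3},
$$\frac{\pi_k+\pi_{k+1}}{\rho_k}
=\frac{Z_\mu-\frac\sigma2\zeta+O_3+\theta O_2}{1+\theta w}.$$
We insert these expansions in $W$. The terms $Z_\mu$ cancel, and
\begin{equation}\label{eq:W}
W=\theta\zeta^2\Bigl(\frac\sigma4\mu+\frac{1-3\sigma}4w^2
+\frac{1+2\sigma}{12}\zeta\Bigr)+\zeta^2(wO_2+\theta O_3+\theta^2O_2).
\end{equation}

\emph{Step 3. Summation by parts.}
Let $w_k$ and $\bar\mu_k$ be the values of $w$ and $\mu$ at the site $k$, and put
$$\tau_k=|w_k|+|\bar\mu_k|^{\frac12}+|\zeta_k|^{\frac12},\quad
d_k=\zeta_k-\zeta_{k-1},\quad E_k=d_k^2+\tau_k^2\zeta_k^2,\quad
\cD=\sum_k\rho_kE_k .$$
Then $\tau_*:=\sup\tau_k\lesssim\sqrt\delta$, and $\sup|w_k|\lesssim\gamma_1\theta$
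by \eqref{eq:hyp}. From the definitions and \eqref{eq:ell},
\begin{gather*}
b_{k+1}-b_k=-\zeta_k-\tfrac12(\bar\mu_k-w_k^2)+O(\tau_k^3),\qquad
\rho_{k-1}=\rho_k(1-w_k+O(\tau_k^2)),\\
|w_k-w_{k-1}|\lesssim\tau_k^2+|d_k|,\qquad
|\bar\mu_k-\bar\mu_{k-1}|\lesssim\zeta_k^2+\zeta_{k-1}^2 .
\end{gather*}
In particular $\tau_{k-1}^2\lesssim\tau_k^2+|d_k|$ and
$\tau_{k-1}^2\zeta_{k-1}^2\lesssim E_k$. It follows that
$S_{x,k}-S_{y,k-1}=d_k+O(\tau_*E_k^{1/2})$, while
$\pi_k=\rho_k(\frac12+O(\tau_*))$.

It also follows that if $A_k$ is one of $\rho_k\bar\mu_k\zeta_k^2$,
$\rho_kw_k^2\zeta_k^2$ and $\rho_k\zeta_k^3$, then
$|A_k-A_{k-1}|\lesssim\tau_*\rho_kE_k$. So $\sum(-1)^kA_k=O(\tau_*\cD)$, and we
may replace $\sigma$ by its mean $\frac12$ when we sum \eqref{eq:W}. With
$\eta_*=\theta+\tau_*+\gamma_1$, identity \eqref{eq:exact} becomes
\begin{equation}\label{eq:main}
\theta^{-1}\la g,X(z)\ra=\sum_k\rho_k\Bigl\{\frac14d_k^2
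+\Bigl(\frac{\bar\mu_k-w_k^2}8+\frac{\zeta_k}6\Bigr)\zeta_k^2\Bigr\}
+O(\eta_*\cD).
\end{equation}

Let $\phi(\zeta)$ be $\zeta^2$ or $\zeta|\zeta|$. Summing the differences of
$\rho_kb_{k+1}\phi(\zeta_k)$, we get
\begin{equation}\label{eq:tele}
\sum_k\rho_k\Bigl\{\Bigl(\frac32w_k^2-\frac12\bar\mu_k-\zeta_k\Bigr)\phi(\zeta_k)
+w_k\phi'(\zeta_k)d_k\Bigr\}=O(\tau_*\cD).
\end{equation}
Add to \eqref{eq:main} one sixth of \eqref{eq:tele} with $\phi=\zeta^2$. Since
$\bar\mu_k=\nu_k+O(\tau_k^3)$ and $\nu_k>0$, we have
$\bar\mu_k=|\bar\mu_k|+O(\tau_k^3)$. Thus
$$\theta^{-1}\la g,X(z)\ra=\sum_k\rho_k\Bigl\{\frac14d_k^2+\frac13w_k\zeta_kd_k
+\frac18w_k^2\zeta_k^2+\frac1{24}|\bar\mu_k|\zeta_k^2\Bigr\}+O(\eta_*\cD).$$
As $(\frac13)^2<4\cdot\frac14\cdot\frac18$, the sum on the right controls
$\cD_0:=\sum\rho_k\{d_k^2+(w_k^2+|\bar\mu_k|)\zeta_k^2\}$. By \eqref{eq:tele}
with $\phi=\zeta|\zeta|$, we have
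$\sum\rho_k|\zeta_k|^3\lesssim\cD_0+\tau_*\cD$, whence $\cD\lesssim\cD_0$.
Therefore $\la g,X(z)\ra\gtrsim\theta\cD$ if $\eta_*$ is small.

If $\cD=0$, then $\zeta=0$, and $\mu_k$ is constant by \eqref{eq:ell}. Then
$b_{k+1}=-P_k(-b_k)$ and $z_k=Z_k(b_k)$. By Lemma \ref{lem:gradient}(1), $b$ has
the form \eqref{eq:sol}.
\end{proof}

By \eqref{eq:subgrad} and Proposition \ref{prop:mono}, $\Lambda(z(t))$ is
nondecreasing along small solutions when $\theta\in[\theta_0/2,\theta_0]$.
We will need a localized form of this fact. Let $D_+$ denote the lower right
Dini derivative.

\begin{corollary}\label{cor:forced}
Let $z$ solve \eqref{eq:z}, and let $\tilde z\in C^1(\R;l^2)$ solve
$\pd_t\tilde z=X(\tilde z)+\cF$. Suppose that for times near $t$ we have
$\tilde z_k=z_k$ for $|k-k_0|\le2$, and put
$n=\cE_{k_0}(z)-\cE_{k_0}(\tilde z)$. If $\tilde z(t)$ satisfies the hypotheses
of Proposition \ref{prop:mono}, then
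$$D_+\{\Lambda(\tilde z)-\theta n\}\ge\la\rho,\cF\ra
-\theta\sum_k|\tilde f_k\cF_k|\,\Pi_k .$$
Here $\rho$, $\pi$ and $\tilde f$ belong to $\tilde z(t)$, and
$\Pi_k=\sum_{i\le k}\pi_i$ for $k<k_0$, $\Pi_k=\sum_{i>k}\pi_i$ for $k\ge k_0$.
\end{corollary}
\begin{proof}
We have $D_+\Lambda(\tilde z)\ge\la g,\cF\ra$ and
$\dot n=-\sum_{k\ge k_0}\tilde f_k\cF_k$.
\end{proof}

The quantity $n$ does not change if $k_0$ moves within an interval on which
$\tilde z=z$.

\section{A virial estimate}
\label{sec:virial}
In this section and the next, $z(t)$ is a fixed solution of \eqref{eq:z} with
$\sup_t\|z(t)\|\le\delta/2$, and $\theta\in[\theta_0/2,\theta_0]$.

A \emph{gap} is a $C^1$-curve $\xi(t)$ with the following properties as
$t\to\infty$: $\dot\xi(t)$ converges;
$\sup_{|k-\xi(t)|\le L}|z_k(t)|\to0$ for each $L$; and
$\cE_{\lceil\xi(t)\rceil}(z(t))$ converges to a number $m(\xi)$.
We also regard $\xi\equiv+\infty$ and $\xi\equiv-\infty$ as gaps, with $m=0$ and
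$m=H(z)$.

A \emph{strip} is a pair of gaps $\xi_\pm$ whose values $m_\pm=m(\xi_\pm)$
satisfy $m_+<m_-$. Then $\xi_+-\xi_-\to\infty$. Let $\hat z(t)$ equal $z(t)$ for
$\xi_-(t)<k<\xi_+(t)$ and $0$ elsewhere. Inside the strip,
$\cE_k(\hat z)=\cE_k(z)-m_++o(1)$.

\begin{lemma}\label{lem:virial}
If $\Lambda(\hat z(t))\to0$ for a strip, then
$\limsup_{t\to\infty}\cE_{\lceil2st\rceil}(z(t))\le m_+$ for every $s>1$.
\end{lemma}
\begin{proof}
Let $\chi\ge0$ be smooth and supported in $[2,3]$, with $\int\chi^6=1$, and let
$\psi=\int_{-\infty}^x\chi^6$. Let $\epsilon>0$ be small, depending on $s$ and on
$m_--m_+$, and let $\ell_1>\epsilon^{-1/2}$. Define
$$I(t,y,\ell)=\sum_k\psi\Bigl(\frac{k-y}\ell\Bigr)h_k(z_k(t)),\qquad
U(t,y)=\max_{0<\ell\le\ell_1}\{I(t,y,\ell)-\ell^{-2}\}-m_+ .$$
The function $U$ is Lipschitz and nonincreasing in $y$. Where it is
differentiable, its derivatives are those of $I$ at a maximizing $\ell$.
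We claim that for large $t$ and $\epsilon\le U(t,y)\le2\epsilon$,
\begin{equation}\label{eq:subsol}
\pd_tI+2s\,\pd_yI\lesssim\ell_1^{-3}\sum_{y\le k\le y+4\ell_1}h_k(z_k)
\end{equation}
at every maximizing $\ell$.

At such a point $\ell^{-2}\le H(z)$, so $\ell$ is large. We have
$\cE_{\lceil y\rceil}(z)\ge m_++\epsilon$, and
$\cE_k(z)\le m_++3\epsilon$ for $k\ge y+3\ell_1$. So for large $t$ the window
$J=[y+\ell,y+4\ell]$ lies inside the strip. Comparison with the scale $\ell/3$
gives
\begin{equation}\label{eq:window}
\cE_k(\hat z)\le3\epsilon+9\ell^{-2}\qquad(k\in J).
\end{equation}
Write $\psi_k$ and $\chi_k$ for the values at $(k-y)/\ell$, and put
$\omega_k=\ell^{-1}\chi_k^6$ and $d_k=f_k-f_{k-1}$. By \eqref{eq:z} and
$2f_{k-1}f_k=f_{k-1}^2+f_k^2-d_k^2$,
\begin{equation}\label{eq:dI}
\pd_tI+2s\,\pd_yI\le\sum_k\omega_k(f_k^2-2sh_k)
-\frac12\sum_k(\psi_k-\psi_{k-1})d_k^2+C\ell^{-3}\sum_{k\in J}h_k .
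\end{equation}
If $\ell<\ell_1$, then $\pd_\ell(I-\ell^{-2})=0$, and so
\begin{equation}\label{eq:conc}
\sum_k\omega_kh_k\ge\tfrac23\ell^{-3}.
\end{equation}

Suppose first that $\ell^{-2}\le\epsilon$. Then $|z_k|\lesssim\sqrt\epsilon$ on
$J$, and the first sum in \eqref{eq:dI} is at most $-(s-1)\sum\omega_kh_k$. This
gives \eqref{eq:subsol} if $\ell=\ell_1$. If $\ell<\ell_1$, the right side of
\eqref{eq:dI} is at most $\{-\frac23(s-1)+C\epsilon\}\ell^{-3}\le0$.

Suppose next that $\ell^{-2}>\epsilon$. Let $b$ be the Riccati solution of
$\hat z(t)$, and let $\tau_k=|b_k|+|f_k|^{1/2}+\ell^{-1}$, which is small.
By \eqref{eq:window} and the hypothesis, $\nu_k\lesssim\ell^{-2}$ on $J$ for
large $t$. Thus
$$b_{k+1}-b_k=-\tfrac12b_k^2-f_k+O(\tau_k^3+\ell^{-2}).$$
For a small constant $\alpha>0$, let
$$T(b,f)=\tfrac13bf^2+\tfrac13b^3f+\tfrac1{10}b^5+\alpha bf|f|,\qquad
T_k=T(b_{k+1},f_k)+\tfrac16(-1)^kf_k^3 .$$
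Since $2h_k-f_k^2=\frac13((-1)^k-1)f_k^3+O(f_k^4)$, Taylor's formula gives
\begin{multline*}
\tfrac12d_k^2+2h_k-f_k^2-(T_k-T_{k-1})\\
=\tfrac12d^2-\tfrac13f^3+(\tfrac12b^2+f)\pd_bT-d\,\pd_fT
+O\bigl((\tau+|d|)(\tau^6+d^2)+\ell^{-2}\tau^4\bigr),
\end{multline*}
with the right side evaluated at $k$. Its main part equals
$$\tfrac12\bigl(d-\tfrac23bf-\tfrac13b^3\bigr)^2+\tfrac7{36}(b^3+2bf)^2
+\tfrac16b^2f^2+\alpha|f|^3+\alpha\,O(b^2f^2+|bfd|).$$
So for small $\alpha$,
$$\tfrac12d_k^2+2h_k-f_k^2\ge T_k-T_{k-1}+\gamma(d_k^2+\tau_k^6)-C\ell^{-6}.$$
Multiply by $\omega_k$ and sum by parts. We have $|T_k|\lesssim\tau_k^5$ and, by
Young's inequality,
$$|\chi_{k+1}^6-\chi_k^6|\,|T_k|\le\tfrac\gamma2\chi_k^6\tau_k^6+C\ell^{-6},\qquad
\psi_k-\psi_{k-1}\ge(1-\gamma)\omega_k-C\ell^{-7}.$$
Hence the right side of \eqref{eq:dI} is at most
$-\frac\gamma2\sum\omega_k|f_k|^3+C\ell^{-5}$. By \eqref{eq:conc} and H\"older's
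inequality, $\sum\omega_k|f_k|^3\gtrsim\ell^{-9/2}$. As $\ell$ is large,
\eqref{eq:subsol} follows.

Let $\Psi$ be a smooth nondecreasing function that passes from $0$ to $1$ on
$[\epsilon,2\epsilon]$, and put
$Y(t)=\int\{\Psi(U(t,y))-\mathbf 1_{y<0}\}\,dy$. By \eqref{eq:subsol},
$\dot Y\le2s+C\epsilon^{-1}\ell_1^{-2}$ for almost all large $t$. For $y>Y(t)$ we
have $U(t,y)\le2\epsilon$. Hence $\cE_k(z(t))\le m_++3\epsilon$ for
$k>Y(t)+3\ell_1$. Since $s>1$ is arbitrary, $\epsilon$ is arbitrarily small and
$\ell_1$ is arbitrarily large, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm:1}}
\label{sec:thm1}
The truncation $\hat z$ is not a solution, and we do not know that the error at
a gap is integrable in time. To get around this, we place a small bump in the
gap, which gives the error a favorable sign.

\begin{lemma}\label{lem:limit}
For every strip, the limit
$\lambda(\theta)=\lim_{t\to\infty}\Lambda_\theta(\hat z(t))$ exists.
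\end{lemma}
\begin{proof}
Suppose $\liminf\Lambda(\hat z)<\lambda<\limsup\Lambda(\hat z)$. Define $\mu_\pm$
by \eqref{eq:mupm} with $\lambda$ and $m_--m_+$ in place of $\Lambda(z)$ and
$H(z)$. Let $\kappa_\pm$ be the corresponding values of $\kappa$. Avoiding at
most two values of $\lambda$, we may assume
$2c(\mu_\pm)\ne\lim\dot\xi_\pm$. In what follows, terms that belong to an
infinite gap are omitted. Constants may depend on $\lambda$.

Let $\omega\in C_0^\infty(-1,1)$ satisfy $\sum_k\omega(k-x)=1$ for all $x$. Let
$\chi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For
small $\epsilon>0$ and signs $s_\pm$, put
$$\psi^\pm_k=e^{\pm\kappa_\pm(k-\xi_\pm)}\omega(k-\xi_\pm),\qquad
\tilde z_k=\chi(k-\xi_-)\chi(\xi_+-k)z_k+\epsilon(s_+\psi^+_k+s_-\psi^-_k).$$
The forcing $\cF$ of $\tilde z$ is supported within distance $3$ of the gaps.
Near $\xi_\pm$ and for large $t$,
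$$\cF_k=\epsilon s_\pm(\pd_t\psi_k^\pm-\psi^\pm_{k-1}+\psi^\pm_{k+1})
+O(\epsilon^2).$$
Let $\Psi(t)=\Lambda(\tilde z)-\theta(n-m_+)$, with $n$ as in Corollary
\ref{cor:forced} and $k_0$ well inside the strip. For large $t$, both
$n-m_+$ and $\Psi-\Lambda(\hat z)$ are $O(\epsilon)$.

Consider a large $t$ with $\Psi(t)=\lambda$. For $k\ge\xi_+-5$ we have
$\tilde z_k=O(\epsilon)$ and $\nu_k=\lambda+O(\epsilon)$. The backward Riccati
recursion is a contraction near $-q_k(\mu_+)$. By Lemma \ref{lem:gradient}(1),
it follows that $b_k=-q_k(\mu_+)+O(\epsilon)$ on this half line. By
\eqref{eq:tail}, $\rho_{k-1}/\rho_k=e^{\kappa_+}+O(\epsilon)$ there. So near
$\xi_+$,
$$\rho_k=\rho_+e^{-\kappa_+(k-\xi_+)}(1+O(\epsilon)),\qquad
\Pi_k\lesssim\rho_+$$
for some $\rho_+>0$. The same argument from $-\infty$ gives
$\rho_k=\rho_-e^{\kappa_-(k-\xi_-)}(1+O(\epsilon))$ and $\Pi_k\lesssim\rho_-$
near $\xi_-$.

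Since $\sum_ke^{\mp\kappa_\pm k}\psi_k^\pm=e^{\mp\kappa_\pm\xi_\pm}$,
\eqref{eq:tail} gives
$$\sum_ke^{\mp\kappa_\pm(k-\xi_\pm)}(\pd_t\psi^\pm_k-\psi^\pm_{k-1}+\psi^\pm_{k+1})
=\pm\kappa_\pm\{2c(\mu_\pm)-\dot\xi_\pm\}.$$
Choose $s_\pm$ to be the sign of the limit of the right side. Then Corollary
\ref{cor:forced} gives
$$D_+\Psi(t)\ge(\gamma\epsilon-C\epsilon^2)(\rho_++\rho_-)>0 .$$
Thus $\Psi$ cannot cross the level $\lambda$ downward at large times. For small
$\epsilon$ this contradicts the choice of $\lambda$. If both gaps are infinite,
the lemma is just the monotonicity of $\Lambda(z(t))$.
\end{proof}

We call a pair $(\mu,m)$, with $\mu>0$, a \emph{persistent wave} if there is a
function $x(t)$ such that for each $L$,
\begin{equation}\label{eq:persist}
\lim_{t\to\infty}\sup_{|k-x(t)|\le L}\bigl\{|z_k(t)-Z_k^{\mu,x(t)}|
+|\cE_k(z(t))-\cE_k(Z^{\mu,x(t)})-m|\bigr\}=0 .
\end{equation}

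\begin{lemma}\label{lem:wave}
If $\lambda(\theta_0)>0$ for a strip, then there is a persistent wave with
$[m,m+H_\mu]\subset[m_+,m_-]$.
\end{lemma}
\begin{proof}
Let $t_j\to\infty$, and let $k_j$ be even integers in the strip whose distances
from $\xi_\pm(t_j)$ tend to infinity. Along a subsequence,
$z_{k+k_j}(t_j+t)\to v_k(t)$ for all $k$ and $t$, where $v$ is a small solution
of \eqref{eq:z}. We may also assume
$\cE_{k+k_j}(z(t_j+t))\to\cE_k(v(t))+m$. By \eqref{eq:z}, $m$ does not depend
on $k$ or $t$. We call $(v,m)$ a \emph{profile}. Clearly
$m_+\le m\le m_--H(v)$. Taking limits of admissible sequences, we get
\begin{equation}\label{eq:upper}
\Lambda_\theta(v(t))\le\lambda(\theta)+\theta(m-m_+)\qquad\text{for all }t .
\end{equation}

Suppose $\lambda=\lambda(\theta)>0$. We claim that every sequence
$t_j\to\infty$ has a subsequence with a profile for which equality holds in
\eqref{eq:upper} at $t=0$.

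The number of sites where
$|\hat z_k(t_j)|\ge\lambda/8$ is bounded, and these sites move away from the
gaps. Along a subsequence they form finitely many clusters of bounded size,
around even integers $k_j^i$ whose mutual distances diverge. Let $(v^i,m^i)$ be
the corresponding profiles, and let $\lambda'$ be the largest of $\lambda/2$ and
the numbers $\Lambda(v^i(0))-\theta(m^i-m_+)$. Let $b^i$ be admissible for
$v^i(0)$ at level $\lambda'+\theta(m^i-m_+)$. For a cutoff $0\le\chi\le1$ equal
to $1$ near $0$, and for large $\ell$, put
$$b_k=\sum_i\chi\bigl((k-k_j^i)/\ell\bigr)\,b^i_{k-k_j^i}.$$
Outside the clusters, the zero sequence satisfies \eqref{eq:riccati} at level
$\lambda/2$. Since $G_k$ is concave in $b$, the sequence $b$ is admissible for
$\hat z(t_j)$ at level $\lambda'+C/\ell+o(1)$. Hence $\lambda\le\lambda'$, which
proves the claim.

For a profile as in the claim, $\Lambda(v(t))\le\Lambda(v(0))$ for all $t$. By
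\eqref{eq:subgrad} and Proposition \ref{prop:mono}, $v(0)=Z^{\mu,x}$ for some
$\mu$ and $x$.

Let $\mathcal S$ be the set of pairs $(\mu,\bar m)$,
$\bar m=m-m_++\frac12H_\mu$, that come from profiles with $v(0)=Z^{\mu,x}$. This
set does not depend on $\theta$. By Lemma \ref{lem:gradient} and the above,
$$\lambda(\theta)=\max\Bigl\{0,\ \sup_{(\mu,\bar m)\in\mathcal S}
(\mu-\theta\bar m)\Bigr\}.$$
So $\lambda$ is convex and nonincreasing. Choose
$\theta\in(\theta_0/2,\theta_0)$ at which it is differentiable. Then
$\lambda(\theta)>0$, and a maximizing pair must have
$\bar m=-\frac{d\lambda}{d\theta}$. Hence the maximizing pair is unique. By the
claim, every sequence $t_j\to\infty$ has a subsequence with a profile
$(Z^{\mu,x},m)$ for this one pair $(\mu,m)$. This implies \eqref{eq:persist}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $(\mu,m)$ be a persistent wave. The sequence $\cE_k(z(t))$ is monotone in
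$k$, and $\cE_k(Z^{\mu,x})$ is strictly increasing in $x$. So
\eqref{eq:persist} determines $x(t)$ up to $o(1)$. Passing to limit solutions, we
see that $x(t+t')-x(t)\to2c(\mu)t'$ uniformly for $t'\in[0,1]$. Interpolating
between integer times, we may assume that $x\in C^1$ and $\dot x\to2c(\mu)$.
If $L(t)\to\infty$ slowly enough and $\dot L\to0$, then $x(t)+L(t)$ and
$x(t)-L(t)$ are gaps, with values $m$ and $m+H_\mu$.

If the intervals $(m,m+H_\mu)$ of two persistent waves meet, their centers stay
at a bounded distance, and so the waves coincide. Otherwise their distance tends
to infinity. The wave with the smaller $m$ lies ahead, so its speed, and hence
its energy, is at least that of the other. Therefore each wave has only finitely
many waves ahead of it. We can list all of them as $(\mu_i,m_i)$, $i=1,2,\dots$,
with
$$m_1<m_2<\cdots,\qquad c_1\ge c_2\ge\cdots>1,\qquad c_i=c(\mu_i).$$

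Put $m_0=H_{\mu_0}=0$. We claim that $m_{i+1}=m_i+H_{\mu_i}$. If not, there is a
strip with $m_+=m_i+H_{\mu_i}$ and $m_-=m_{i+1}$. It contains no persistent
wave. By Lemmas \ref{lem:limit}, \ref{lem:wave} and \ref{lem:virial},
$\limsup\cE_{\lceil2st\rceil}(z(t))\le m_+$ for all $s>1$. This is impossible
for $s<c_{i+1}$, since the $(i+1)$-th wave then lies ahead of $2st$.

Next we claim that for every $s>1$,
\begin{equation}\label{eq:budget}
\limsup_{t\to\infty}\cE_{\lceil2st\rceil}(z(t))\le\sum_{c_i\ge s}H_{\mu_i}.
\end{equation}
If some $c_i$ is less than $s$, take the first such $i$. The left side is then
at most $m_i$, which equals the right side. Otherwise the list is finite. If
$\sum H_{\mu_i}<H(z)$, we apply the same three lemmas to the strip with
$\xi_-\equiv-\infty$ and $m_+=\sum H_{\mu_i}$. This proves \eqref{eq:budget}.

Given $s>1$, choose $s'\in(1,s)$ so that no $c_i$ lies in $[s',s)$. By
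\eqref{eq:persist} and by \eqref{eq:budget} for $s'$, the waves with $c_i\ge s$
carry all the energy in $k\ge2s't$ as $t\to\infty$. This gives
\eqref{eq:resolution} for $n\ge st$. The region $n\le-st$ is treated by symmetry.
All the waves separate from each other, so the sum of their energies is at most
$H(z)$.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}
\label{sec:thm2}
We first show that $H$ and $\Lambda$ together control the distance to the
solitary waves. Let $\cH(\lambda)=H_\mu$, where
$\lambda=\mu-\frac\theta2H_\mu$. The function $\cH$ is convex, and
$\cH'(\lambda)\asymp\sqrt\lambda$. Put $\Sigma(z)=H(z)-\cH(\Lambda(z))$.

\begin{lemma}\label{lem:coercive}
Let $\mu\asymp\eps^2$ and $\|z-Z^{\mu,x}\|=\eta\le\alpha\eps^{3/2}$, where
$\eps$ and $\alpha$ are small. Then, uniformly for $0<\theta\le\theta_0$,
\begin{gather}
\label{eq:co1}
|\Lambda(z)-\Lambda(Z^{\mu,x})|\lesssim\eps^{\frac12}\eta,\qquad
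0\le\Sigma(z)\lesssim\eta^2,\\
\label{eq:co2}
\|z-Z^{\mu_+,x'}\|^2\lesssim\Sigma(z)\quad\text{for some $x'$ with
$|x'-x|\lesssim\eps^{-1}$},\\
\label{eq:co3}
|b_k|\lesssim\eps,\qquad \rho_k\lesssim\eps e^{-\gamma\eps|k-x|},\qquad
|\rho_{k+1}-2\rho_k+\rho_{k-1}|\lesssim(\eps^2+|z_k|)\rho_k .
\end{gather}
Here $\mu_+$ is given by \eqref{eq:mupm}.
\end{lemma}
\begin{proof}
Whenever $\Lambda(z)>0$, summation of \eqref{eq:cell} gives
$$\sum_kS_k=H(z)-\tfrac12(H_{\mu_+}+H_{\mu_-}),\qquad
\mu_--\mu_+=\theta\sum_kS_k .$$
Since $S_k\asymp\zeta_k^2$ by \eqref{eq:ell}, we get
$\Sigma(z)\asymp\|\zeta\|^2$ and $|\mu_k-\mu_+|\lesssim\Sigma(z)$.

Let $g$ be the sequence in \eqref{eq:subgrad} built from \eqref{eq:sol} for
$Z=Z^{\mu,x}$. Since $\rho_{k-1}/\rho_k=1-b_k+O(\eps^2)$ in this case, we have
$\|g\|\lesssim\eps^{1/2}$. Hence $\Lambda(z)\ge\Lambda(Z)-C\eps^{1/2}\eta$. The
opposite bound follows from $\cH(\Lambda(z))\le H(z)\le H_\mu+C\eps^{3/2}\eta$.
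By \eqref{eq:subgrad} and the convexity of $\cH$,
$$0\le\Sigma(Z+v)\le\la H'(Z)-\cH'(\Lambda(Z))g,v\ra+C\|v\|^2$$
for all small $v$. So the linear term vanishes, and \eqref{eq:co1} follows.

Write $b_k=Q_k(\sqrt{\mu_k}\,\omega_k,\mu_k)$. We have
$b_{k+1}=-P_k(-b_k,\mu_k)+O(|\zeta_k|)$, and the map $b\mapsto-P_k(-b)$
corresponds to $\Phi^1$. So as long as $|\omega_k|\le2$,
$$\omega_{k+1}=\omega_k-\tfrac12\sqrt{\mu_k}\,(1-\omega_k^2)
B_1(\sqrt{\mu_k}\,\omega_k,\mu_k)+O(\eps^{-1}|\zeta_k|),$$
where $B_1$ is smooth and $B_1(0,0)=1$. Choose $k_0$ with
$\omega_{k_0}\ge0>\omega_{k_0+1}$. Then $\omega_{k_0}$ is small. Let $\bar\omega$
be the corresponding sequence for the wave $Z^{\mu_+,x'}$, with $x'$ chosen so
that $\bar\omega_{k_0}=\omega_{k_0}$. The difference $\Delta=\omega-\bar\omega$
satisfies
$$\Delta_{k+1}=\bigl\{1+\sqrt{\mu_+}\,\bar\omega_k+O(\eps|\Delta_k|+\eps^2)\bigr\}
\Delta_k+\eps^{-1}O\bigl(|\zeta_k|+\Sigma(z)(1-\bar\omega_k^2)\bigr).$$
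The forcing has norm $O(\eps^{-1}\|\zeta\|)$, and $\bar\omega_k$ is close to
$-\tanh(\sqrt{\mu_+}(k-x')/2)$. We solve outward from $k_0$. While $|\Delta_k|$
is small, the Green function is $O(e^{-\gamma\eps|k-k'|})$. By induction on
$|k-k_0|$,
$$\|\Delta\|_{l^\infty}\lesssim\eps^{-\frac32}\|\zeta\|\lesssim\alpha,\qquad
\|\Delta\|\lesssim\eps^{-2}\|\zeta\| .$$
By \eqref{eq:cell}, $z_k=Z_k(b_k,\mu_k)+O(|\zeta_k|)$, and $Z_k(b_k,\mu_k)$ is
$\mu_k(1-\omega_k^2)$ times a smooth function of
$(\sqrt{\mu_k}\,\omega_k,\mu_k)$. Thus
$$|z_k-Z_k^{\mu_+,x'}|\lesssim|\zeta_k|+\eps^2|\Delta_k|
+\Sigma(z)(1-\bar\omega_k^2).$$
This proves \eqref{eq:co2}; the bound on $x'-x$ holds because both waves are
close to $z$. Finally, \eqref{eq:co3} follows from
$\rho_{k-1}/\rho_k=1-b_k+O(\eps^2)$ and $b_{k+1}-b_k=-z_k+O(\eps^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
We measure positions in the variable $k$. For waves that move to the left, all
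definitions and computations are to be reflected.

\emph{Step 1. Modulation.}
Let $R^i$ be the wave with speed $c_{i,0}$ and center $x_i$, and let
$v=z-\sum R^i$. Fix an odd nonzero $\phi\in C_0^\infty(-1,1)$ with
$x\phi(x)\ge0$. We determine the centers by
\begin{equation}\label{eq:orth}
\sum_k\phi(\eps(k-x_i))v_k=0,\qquad1\le i\le N .
\end{equation}
By \eqref{eq:size}, the Jacobian of these equations is diagonally dominant, with
diagonal entries of size $\eps^2$. Suppose $z$ is within $\alpha\eps^{3/2}$ of a
sum of the given waves at well separated centers, with $\alpha$ small. Then the
implicit function theorem gives a locally unique solution of \eqref{eq:orth},
and $\|v\|$ is at most a constant times that distance.

Let $d(t)=L/4+\gamma_2\eps^3t$ with a small constant $\gamma_2>0$. Consider a
time interval $[0,T]$ on which
\begin{equation}\label{eq:boot}
\|v(t)\|\le\alpha\eps^{\frac32},\qquad\eps(x_{i+1}(t)-x_i(t))\ge4d(t).
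\end{equation}
Near $x_i$ we have
$f_k(z)-\sum_jf_k(R^j)=v_k+O(\eps^2|v_k|+v_k^2+\eps^4e^{-\gamma L})$.
Differentiate \eqref{eq:orth} and sum by parts. The terms linear in $v$ cancel up
to $O(\eps^{5/2}\|v\|)$, because $\dot x_i$ is close to $2$. We obtain
\begin{equation}\label{eq:xdot}
|\dot x_i-2c_{i,0}|\lesssim\eps^{\frac12}\|v\|+\eps^2e^{-\gamma L}.
\end{equation}
For small $\alpha$, $\gamma_2$ and $1/L_0$, this improves the second inequality
in \eqref{eq:boot}.

\emph{Step 2. Almost monotonicity.}
Let $\chi$ be smooth and increasing from $0$ to $1$ on $[-1,0]$. Put
$\chi_k^i=\chi(d(t)-\eps|k-x_i(t)|)$ and $z^i=\chi^iz$. Then
$\|z^i-R^i\|\lesssim\|v\|+\eps^{3/2}e^{-\gamma L}$, so Lemma \ref{lem:coercive}
applies to $z^i$. Take $\theta=K\eps$, with $K$ so large that \eqref{eq:co3}
implies \eqref{eq:hyp}. Let $\cF$ be the forcing of $z^i$, and let
$f^i_k=h_k'(z^i_k)$. Dropping the index $i$ on $\chi$, we have
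$$\la\rho,\cF\ra=\sum_k\{\rho_kz_k\pd_t\chi_k
+(\rho_{k+1}\chi_{k+1}-\rho_{k-1}\chi_{k-1})f_k-(\rho_{k+1}-\rho_{k-1})f_k^i\}.$$
The summand vanishes except on $O(\eps^{-1})$ sites where $\chi$ varies. There
$\rho_k\lesssim\eps e^{-\gamma d}$ and $\Pi_k\lesssim e^{-\gamma d}$.
Its nonlinear part is $O(\eps\rho_kz_k^2)$. Its linear part is
$$z_k\{\rho_k\pd_t\chi_k+\rho_{k+1}(\chi_{k+1}-\chi_k)
+\rho_{k-1}(\chi_k-\chi_{k-1})\}=O\bigl((\eps^3|z_k|+\eps z_k^2)\rho_k\bigr),$$
by \eqref{eq:co3} and $\pd_t\chi=-2\pd_k\chi+O(\eps^3)$. Since
$\|z\|\lesssim\eps^{3/2}$, we get
$|\la\rho,\cF\ra|\lesssim\eps^5e^{-\gamma d}$. Also
$\sum|f^i_k\cF_k|\lesssim\eps\|z\|^2+\|z\|^3\lesssim\eps^4$.

Let $\lambda_i=\Lambda(z^i)$, and let $n_i$ be the quantity $n$ for $z^i$, with
$k_0$ near $x_i$. Integrating the inequality of Corollary \ref{cor:forced}, we
obtain
\begin{equation}\label{eq:almost}
\lambda_i(t)-\theta n_i(t)\ge\lambda_i(0)-\theta n_i(0)-C\eps^2e^{-\gamma L}.
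\end{equation}

\emph{Step 3. Conservation of energy.}
Put
$$\Sigma_*=H(z)-\sum_i\cH(\lambda_i)
=\sum_k\Bigl\{h_k(z_k)-\sum_ih_k(z_k^i)\Bigr\}+\sum_i\Sigma(z^i).$$
All terms on the right are nonnegative, and the first sum is comparable to
$\sum_k(1-\sum_i\chi_k^i)z_k^2$. Up to $O(\Sigma_*)$, the quantity $n_i$ is the
sum of $\cH(\lambda_j)$ over the waves ahead of the $i$-th. By \eqref{eq:co1},
$\Sigma_*(0)\lesssim\eta^2$ if $\gamma_0$ is small.

Let $\Delta_i=\cH(\lambda_i(t))-\cH(\lambda_i(0))$. Conservation of $H$ and
\eqref{eq:almost} give
$$\sum_i\Delta_i+\Sigma_*(t)=\Sigma_*(0),\qquad
\Delta_i\ge-C\eps^2\Bigl(\sum_j|\Delta_j|+\Sigma_*(t)\Bigr)-C\eta^2 .$$
Hence $\sum|\Delta_i|+\Sigma_*(t)\lesssim\eta^2$. Together with \eqref{eq:co1} at
$t=0$, this gives $|\lambda_i(t)-\Lambda(R^i)|\lesssim\eps^{1/2}\eta$. By
\eqref{eq:co2} and \eqref{eq:size}, $z(t)$ lies within $C\eta$ of a sum of waves
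with speeds $c_{i,0}$ and centers near $x_i(t)$. So $\|v(t)\|\le C\eta$, with
$C$ independent of $\alpha$. For small $\delta_1$ and $1/L_0$ this improves
\eqref{eq:boot}. Therefore \eqref{eq:boot} and \eqref{eq:orbital} hold for all
$t\ge0$.

\emph{Step 4. Asymptotics.}
Apply Theorem \ref{thm:1}. Each wave with $|c|\ge c_*$ has norm
$\gtrsim\eps^{3/2}$, which is much larger than $\eta$. By \eqref{eq:persist} and
\eqref{eq:orbital}, its center stays within $O(\eps^{-1})$ of some $x_i(t)$ for
large $t$. Conversely, by \eqref{eq:xdot} each $R^i$ lies deep inside the region
in \eqref{eq:asymp}, and so it must be matched by such a wave. Since the waves in
Theorem \ref{thm:1} separate, the correspondence is one to one, and matched waves
differ by $O(\eta)$ in $l^2$ for large $t$. Comparing energies, we get
$|c_{i,+}-c_{i,0}|\lesssim\eps^{1/2}\eta$. Finally we deform $x_i(t)$, at large
times, into the center of the matched wave. This changes \eqref{eq:orbital} only
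by $O(\eta)$, and it gives \eqref{eq:asymp} and \eqref{eq:speeds}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:3}]
Let $\phi_k(t)=\eps^2\varphi(\eps^3t/24,\eps(k/2-t))$ and
$A_k=\phi_k+\frac18(-1)^k\phi_k^2$. Then
$h_k'(A_k)=\phi_k+\frac14\phi_k^2-\frac18(-1)^k\phi_k^2+O(\phi_k^3)$. Taylor's
formula and the KdV equation give $\|\dot A-X(A)\|\lesssim\eps^{13/2}$, and
$\|\dot A\|_{l^\infty}\lesssim\eps^3$. Let
$E=H(z)-H(A)-\la H'(A),z-A\ra\asymp\|z-A\|^2$. By the skew symmetry in
\eqref{eq:z},
$$\dot E=\la H'(z)-H'(A)-H''(A)(z-A),\dot A\ra-\la H'(z)-H'(A),\dot A-X(A)\ra
\lesssim\eps^3E+\eps^{\frac{13}2}E^{\frac12}.$$
So $\|z-A\|\le C_T(\delta+\eps)\eps^{3/2}$ for $0\le t\le24T\eps^{-3}$.

As $T\to\infty$, $\varphi(T)$ approaches in $H^1$ a sum of translates of
$a_i^2\sech^2a_iY$, ordered by speed and with diverging distances \cite{GGKM}.
Choose $T$ large, and then $\delta$ and $\eps_0$ small. Theorem \ref{thm:2} then
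applies at $t=24T\eps^{-3}$, with $A_0\eta\le\alpha\eps^{3/2}$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:cm}}
\label{sec:app}
We follow the reduction of Iooss \cite{Io}, in the form without a phase space
used by Faye and Scheel \cite{FS}. With $F=F_1$, equation \eqref{eq:tw} reads
$$(1-\cA^2)F=N(F,c):=F-c^2(V')^{-1}(F).$$
We cut off $N$ outside a small neighborhood of $F=0$, so that its Lipschitz
constant in $F$ is small for $c$ near $1$. The symbol of $1-\cA^2$ satisfies
$$(1-\xi^{-2}\sin^2\xi)^{-1}=1+3\xi^{-2}+\hat k(\xi),$$
where $\hat k$ is analytic and $O(\la\xi\ra^{-2})$ in a strip
$|\Im\xi|\le2\eta_0$. Let $C_\eta$ be the space of continuous functions that are
$O(e^{\eta|x|})$, where $0<\eta\le\eta_0$. On $C_\eta$, the kernel of $1-\cA^2$
is spanned by $1$ and $x$. There is a right inverse $\mathcal K$, bounded locally
uniformly in $\eta$, which we normalize by $\mathcal Kg(0)=0$ and
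$\mathcal Kg(1)=\mathcal Kg(-1)$. So the solutions in $C_{\eta_0}$ of the cut off
equation are those of
\begin{equation}\label{eq:fix}
F=\alpha_0+\alpha_1x+\mathcal KN(F,c),\qquad\alpha_0,\alpha_1\in\R .
\end{equation}

We use the standard smoothness theorem for such equations (Vanderbauwhede and
van Gils \cite{VG}). It states that if $N$ has bounded derivatives and its
Lipschitz constant is small, depending on $m$, then \eqref{eq:fix} has a unique
solution, which is a $C^m$-function of $(\alpha_0,\alpha_1,c)$ with values in
$C_{\eta_0}$.

Since $F-N(F,c)=\cA^2F$, the solution is also smooth in $x$.
Near the origin we may use $(F(0),F'(0))$ as parameters, and the cutoff is
inactive for $|x|\le10$. By translation invariance, these solutions are those of
an equation
$$F''=\mathcal N(F,F',c).$$
The function $\mathcal N$ is even in $F'$ and vanishes at $F=F'=0$. It has no
linear part at $c=1$. Give $F$ and $c-1$ weight $2$ and $F'$ weight $3$. Then
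$\mathcal N=O_4$ and $F''''=O_6$. Comparing $\cA^2F=F+\frac13F''+O_6$ with
$c^2(V')^{-1}(F)$, we find
\begin{equation}\label{eq:N}
\mathcal N=6(c-1)F-\tfrac32F^2+O_6 .
\end{equation}

The first integral $\Gamma$ is even in $F'$. At $c=1$ its quadratic part,
computed on $F=\alpha_0+\alpha_1x$, is $\frac13F'^2$. By Whitney's theorem on
even functions \cite{Wh}, $\Gamma=\widetilde\Gamma(F,F'^2,c)$ for a smooth
function $\widetilde\Gamma(F,Y,c)$ with $\pd_Y\widetilde\Gamma\ne0$. The function
$\widetilde{\mathcal N}=-\pd_F\widetilde\Gamma/(2\pd_Y\widetilde\Gamma)$
satisfies $\widetilde{\mathcal N}(F,F'^2,c)=\mathcal N$, because $\Gamma$ is
conserved. The level $\widetilde\Gamma=0$ is a graph $Y=Y(F,c)$, with $Y(0,c)=0$
and $\pd_FY=2\widetilde{\mathcal N}(F,Y,c)$. By \eqref{eq:N},
$$Y=F^2\{6(c-1)-F+O(F^2+(c-1)^2)\}.$$
The factor in braces is smooth and vanishes on a curve $F=\mu$, $c=c(\mu)$, with
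$c(\mu)=1+\mu/6+O(\mu^2)$. Hence $Y=F^2(\mu-F)B(F,\mu)^2$ with $B(0,0)=1$.

Now let $w'=-\frac12RB(R,\mu)$ and $F=R=\mu-w^2$. Then $F'=wFB$, so $F'^2=Y$ and
$\Gamma=0$. Differentiating, we get $F''=\mathcal N(F,F',c)$ wherever $F'\ne0$,
and hence everywhere by continuity in $(w,\mu)$. Conversely, a small solitary
wave solves \eqref{eq:fix} and has $\Gamma=0$. So it is the homoclinic orbit
$F'^2=Y$, $0<F\le\mu$. \qed

\end{document}
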